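# Bristol models with extendible cardinals, and a counterexample to the Axiom of Choice Conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $V$ be any model of ZFC and let $c$ be a Cohen or random real over $V$. We construct a model $N$ of ZF between $V$ and $V[c]$ in which all Kinna–Wagner principles fail and every extendible cardinal of $V$ is still extendible. Supercompact cardinals and Vopěnka's Principle are also preserved. Hence, if ZFC with an extendible cardinal is consistent, ZF does not prove Woodin's Axiom of Choice Conjecture.

## 1. Introduction

The Kinna–Wagner principle $\mathsf{KWP}$ says that, for some ordinal $\gamma$, every set injects into $\mathcal P^\gamma(\mu)$ for some ordinal $\mu$. We use the following definitions in ZF. Under choice they are equivalent to the usual ones, the second by Magidor's theorem (see [14]).

* $\delta$ is *extendible* if for each $\eta>\delta$ there is an elementary $j:V_{\eta+1}\to V_{\eta'+1}$ with critical point $\delta$ and $j(\delta)>\eta$.
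* $\delta$ is *supercompact* if for each $\beta>\delta$ and $x\in V_\beta$ there are $\alpha<\delta$ and an elementary $j:V_\alpha\to V_\beta$ with $j(\operatorname{crit}j)=\delta$ and $x\in\operatorname{ran}j$.
* *Vopěnka's Principle* says that every definable proper class of structures in a fixed language has two distinct members, one of which embeds elementarily into the other.

Woodin's *Axiom of Choice Conjecture* [14, Definition 29] asserts, in ZF, that if $\delta$ is extendible then collapsing $V_\delta$ to be countable forces the Axiom of Choice.

### Previous results

Karagila [9], building on the work of the 2011 Bristol workshop, constructed a model between $L$ and a Cohen extension $L[c]$ which is not of the form $L(x)$ and in which $\mathsf{KWP}$ fails (see also [10]). The workshop was motivated by Woodin's conjecture, but the construction uses scales that do not exist above a supercompact cardinal. In [9, §7] Karagila asks whether it can be carried past such cardinals so as to refute the conjecture, and whether it can start from a random real.

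Hayut and Shani [6] removed the hypotheses on the ground model. For every model $V$ of ZF and Cohen real $c$, they found an intermediate model which is not of the form $V(x)$, fails $\mathsf{KWP}$, and has no set-generic extension satisfying choice. Their theorem allows large cardinals in $V$, but does not assert that they remain large in the intermediate model.

Hayut and Karagila [5] studied the lifting of embeddings to symmetric extensions. De Groot and Wołoszyn [3] proved that symmetric extensions preserve Vopěnka's Principle (see also [11]). However, choice can always be forced over a set-sized symmetric extension of a ZFC model [1]. Karagila and Schilhan [12] showed that, over a ZFC ground, the intermediate models of the form $V(x)$ are exactly those satisfying $\mathsf{KWP}$. The recent preprint [4] also concerns large cardinals and small violations of choice. I have not been able to consult its text, and nothing below depends on it.

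### The new result

A *fixed point* means a cardinal $\lambda=\beth_\lambda$.

**Theorem.** Let $V\models\mathrm{ZFC}$ and let $c$ be a Cohen or random real over $V$. There is a transitive class $N\models \mathrm{ZF}$, definable with parameters in $V[c]$, such that $V\subseteq N\subseteq V[c]$ and the following hold.

1. $N\ne V(x)$ for every set $x$, $\mathsf{KWP}$ fails in $N$, and no set forcing over $N$ forces choice.
2. Suppose that in $V$, $\lambda$ is a fixed point, $j:V_\lambda\to V_{\lambda'}$ is elementary with critical point $\kappa$, and $\kappa<\alpha<\min(\lambda,j(\kappa))$. Then $N$ contains an elementary embedding $V_\alpha^N\to V^N_{j(\alpha)}$ extending $j{\restriction}V_\alpha$.
3. Every extendible cardinal of $V$ is extendible in $N$, and every supercompact cardinal of $V$ is supercompact in $N$. If Vopěnka's Principle holds in $V$, it holds in $N$.

Parts (2) and (3), and the random case of (1), are the new assertions. Unlike [6], we assume choice in $V$.

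**Corollary.** If ZFC with an extendible cardinal is consistent, then so is ZF + "there is an extendible cardinal" + "no set forcing forces choice". In that case ZF does not prove the Axiom of Choice Conjecture.

### Method

We build permutation models whose atoms lie in levels. Each level has enough room to hold equivariant copies of much lower levels, and this puts elementary embeddings inside the models. A forcing then codes every atom by lower atoms. We show that this forcing has a generic filter in $V$, so only the bottom level needs the real $c$.

Several ideas are borrowed. Iterated generic subsets come from Monro [13], the use of symmetry to find generic filters from [9], and the use of cofinal threads at limit levels from [9, 6]. Atoms are replaced by sets as in the Jech–Sochor theorem [7], and embeddings are lifted by Silver's method of master conditions.

We use the basic theory of permutation models [7, Chapter 4] and of forcing over ZFA, set theory with atoms [2]. The forcing theorem holds over ZFA, generic extensions satisfy ZFA, and the pure sets of a ZFA model satisfy ZF. Sections 2–5 take place in $V$.

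## 2. Supports

Put $\nu_\xi=\aleph_0$ for finite $\xi$ and $\nu_\xi=|\xi|^+$ otherwise. Let $H_\xi=H(\nu_\xi)$, and note that $H_{\xi+1}=H_\xi$. Let $\xi^-$ be the largest fixed point $\le\xi$, or $0$ if there is none. A set is *cofinal in* $\xi>0$ if it meets $[\eta,\xi)$ for every $\eta<\xi$. We use this term for successor $\xi$ as well.

A set $L$ of ordinals is *thin* if there is a function $\rho$ on $L\setminus\{0\}$ such that $\rho(\xi)<\xi$ for all $\xi$, and
$$|\{\xi:\rho(\xi)<\eta\}|<\nu_\eta\quad\text{for all }\eta .$$
It is *sparse* if both $L$ and $L^-=\{\xi^-:\xi\in L\}$ are thin.

**Lemma 2.1.**

(a) Singletons are sparse. Thin sets and sparse sets are closed under subsets and finite unions.

(b) If $\mu$ is an infinite cardinal, a union of at most $\mu$ thin sets of ordinals greater than $\mu$ is thin.

(c) Every $\xi>0$ has a sparse cofinal subset.

(d) If $j$ is as in the Theorem and $L\in V_\lambda$ is thin, then $\kappa\notin j(L)$.

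*Proof.* Part (a) is immediate. For (b), use $\rho(\xi)=\max(\mu,\rho_k(\xi))$, where $\rho_k$ is the witness for the first set containing $\xi$.

For (c), we may assume that $\xi$ is a limit. If it is a limit of fixed points, take the fixed points below $\xi$ that have an immediately preceding fixed point, and map each to that predecessor. Otherwise take the successor ordinals in a final segment of $\xi$ that contains no fixed point.

For (d), suppose $\kappa\in j(L)$ and let $\eta=j(\rho)(\kappa)<\kappa$. The set $S=\rho^{-1}\{\eta\}$ has size less than $\kappa$. So $\kappa\in j(S)=j[S]$, which is impossible. ∎

We define columns and supports together, by recursion on rank. A *column of level $\xi$* is a triple $i=(\xi,s(i),\ell)$, where $s(i)$ is a support whose members have level at most $\xi$, and $\ell\in H_\xi$. We call $\ell$ the *label* of $i$, and write $i'\prec i$ for $i'\in s(i)$. A *support* is a set $u$ of columns such that:

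* $u$ is downward closed under $\prec$ and is a finite union of $\prec$-chains;
* $u$ has finitely many members on each level, and its set of levels $\operatorname{lev}(u)$ is sparse.

The relation $\prec$ is a well-founded partial order. Write $u_\xi$ for the members of $u$ of level $\xi$, and $u{\restriction}\xi$ for those of level less than $\xi$. Finite unions and downward closed subsets of supports are supports, and every column lies in a support. By induction on rank, the collection $I_\xi$ of columns of level $\xi$ is a subset of $H_\xi$.

A downward closed set meets each chain in an initial segment. Therefore
$$u{\restriction}\xi\text{ has fewer than }\nu_\xi\text{ downward closed subsets.}\tag{2.1}$$

Given a support $v$, a sparse set $\Lambda$, and labels $\ell_\eta\in H_\eta$ for $\eta\in\Lambda$, define $w=\{w(\eta):\eta\in\Lambda\}$ recursively by
$$w(\eta)=\bigl(\eta,\ v{\restriction}(\eta+1)\cup w{\restriction}\eta,\ \ell_\eta\bigr).$$
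We call $w$ a *chain over $v$*. The set $v\cup w$ is a support, $w\cap v=\varnothing$ by Foundation, and
$$i\preceq w(\eta)\quad\text{for all }\eta\in\Lambda\text{ and }i\in(v\cup w){\restriction}(\eta+1).\tag{2.2}$$

## 3. The permutation models

We recursively define sets $A_\xi$, groups $G_\alpha$ of level-preserving permutations of $A_{<\alpha}=\bigcup_{\xi<\alpha}A_\xi$, and subgroups $G_\alpha(u)$ for supports $u$. A subgroup of $G_\alpha$ is *open* if it contains some $G_\alpha(u)$. We write $g{\restriction}\xi$ for $g{\restriction}A_{<\xi}$. Put
$$C_\xi=\omega\times\bigl(\{\varnothing\}\cup\{(\zeta,\eta,gU):\zeta,\eta<\xi^-,\ g\in G_\eta,\ U\le G_\eta\text{ open}\}\bigr),\qquad A_\xi=I_\xi\times C_\xi .$$
For a set $u$ of columns, let $A_\xi(u)=u_\xi\times C_\xi$ and $A(u)=\bigcup_\xi A_\xi(u)$. A set is *small* if it is contained in $A(u)$ for some support $u$.

An element $h\in G_\xi$ acts on $C_\xi$ by multiplying each coset on the left by the appropriate $h{\restriction}\eta$. Its *flat action* on $A_\xi$ is $h^\flat(i,x)=(i,hx)$. When the level $\xi$ is understood, $g^\flat$ abbreviates $(g{\restriction}\xi)^\flat$.

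Let $g$ be a level-preserving permutation of $A_{<\alpha}$ with $g{\restriction}\xi\in G_\xi$ for all $\xi<\alpha$. Define its *twists* $k_\xi(g)$ by
$$g{\restriction}A_\xi=k_\xi(g)\circ g^\flat .$$
Say that $g$ is *$u$-tame* if each $k_\xi(g)$ is the identity outside $A_\xi(u)$ and commutes with $h^\flat$ for all $h\in G_\xi(u)$. Let $G_\alpha$ consist of the permutations that are $u$-tame for some support $u$. Let $G_\alpha(u)$ consist of those $g\in G_\alpha$ that act flatly on $A(u)$, meaning that each $k_\xi(g)$ is the identity on $A_\xi(u)$.

Clearly $G_\alpha(u\cup v)=G_\alpha(u)\cap G_\alpha(v)$, and $u$-tame implies $v$-tame when $u\subseteq v$. The next lemma is proved along with the recursion.

**Lemma 3.1.** The $u$-tame permutations form a group which normalizes $G_\alpha(u)$. Thus $G_\alpha$ is a group and its open subgroups form a normal filter. Every sequence of twists with the two properties required for $u$-tameness comes from a $u$-tame permutation. For $\eta\le\alpha$, restriction maps $G_\alpha(u)$ onto $G_\eta(u)$.

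*Proof.* We have
$$k_\xi(gh)=k_\xi(g)\,g^\flat k_\xi(h)(g^\flat)^{-1},\qquad k_\xi(g^{-1})=(g^\flat)^{-1}k_\xi(g)^{-1}g^\flat .\tag{3.1}$$
If $g$ is $u$-tame, then $g{\restriction}\xi$ normalizes $G_\xi(u)$ by induction. So (3.1) shows that the $u$-tame permutations form a group. It also shows that $G_\alpha(u)$ is a subgroup.

For $u$-tame $g$ and $h\in G_\alpha(u)$, the map $ghg^{-1}$ acts on $A_\xi(u)$ as
$$k_\xi(g)(ghg^{-1})^\flat k_\xi(g)^{-1}=(ghg^{-1})^\flat .$$
So $g$ normalizes $G_\alpha(u)$. A permutation with prescribed twists is built by recursion on levels. For the last assertion, extend by trivial twists. ∎

Inductively, $C_\xi$ is a subset of $V_\omega$ if $\xi^-=0$, and of $V_{\xi^-}$ otherwise. Hence $A_\xi\subseteq H_\xi$. In particular $A_0$ is countably infinite. Note that $G_\alpha(u)$ fixes $A_0(u)$ pointwise.

**Lemma 3.2.** Let $\xi\le\beta$ and $\xi^->0$. Suppose $G_\beta(w)$ acts on a set $Z$ of size at most $\xi^-$. Suppose that for each $z\in Z$ there are $\eta<\xi^-$ and a support $v$ such that $h$ fixes $z$ whenever $h{\restriction}\eta\in G_\eta(v)$. Then there is an equivariant injection $Z\to C_\xi$.

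*Proof.* Enumerate the orbits by ordinals $\zeta<\xi^-$. Choose $z$ in orbit $\zeta$, with stabilizer $S$, and take $\eta,v$ as in the hypothesis. The group $U=\{h{\restriction}\eta:h\in S\}$ contains $G_\eta(v\cup w)$, so it is open. Since $S$ contains the kernel of restriction to $\eta$, we have $h\in S$ if and only if $h{\restriction}\eta\in U$. Map $hz$ to $(0,(\zeta,\eta,(h{\restriction}\eta)U))$. ∎

**Moving columns.** Let $u\subseteq v$ be supports and let $\Lambda=\operatorname{lev}(v\setminus u)$. For $\eta\in\Lambda$, fix $\ell_\eta\in H_\eta$ and an enumeration $b_\eta=(i_0,\dots,i_{n-1})$ of $v_\eta\setminus u_\eta$. Let $w$ be the chain over $v$ with labels $(b_\eta,\ell_\eta)$. The associated *move* is the permutation $g$ whose twist at $\eta\in\Lambda$ interchanges
$$(i_m,(t,x))\longleftrightarrow(w(\eta),(nt+m,x))$$
and fixes everything else. Its other twists are trivial.

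These twists commute with all flat actions. Hence $g$ is $(v\cup w)$-tame, acts flatly on $A(u)$, and maps $A(v\setminus u)$ onto $A(w)$. Moreover, $g{\restriction}\xi$ is determined by $w{\restriction}\xi$.

From now on we regard the members of the $A_\xi$ as atoms. Let $\mathcal M_\alpha$ be the permutation model with atoms $A_{<\alpha}$ given by $G_\alpha$ and its open subgroups. We say that $u$ *supports* $x$ if $G_\alpha(u)$ fixes $x$. For $x$ built from atoms of level less than $\eta\le\alpha$, Lemma 3.1 shows that this means the same in $G_\eta$ and in $G_\alpha$. Thus $\mathcal M_\eta\subseteq\mathcal M_\alpha$, and
$$x\in\mathcal M_\alpha\text{ and }x\subseteq\mathcal M_\eta\ \Longrightarrow\ x\in\mathcal M_\eta .\tag{3.2}$$
Sets built from atoms are coded in $V$ as usual, and the pure sets are identified with $V$. Membership in $H_\xi$ or $V_\lambda$ refers to these codes.

## 4. The coding forcing

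Let $\Theta_\xi$ be the set of small $y\subseteq A_{<\xi}$ that belong to $\mathcal M_\xi\cap H_\xi$. For a set $X$ of atoms, put
$$D_\xi(X)=\{(y,a)\in\Theta_\xi\times(X\cap A_\xi):\ y\setminus X\subseteq A_{<\eta}\text{ for some }\eta<\xi\},$$
and $D(X)=\bigcup_\xi D_\xi(X)$. Then $D_0(X)=\varnothing$ and $D(X)\cap D(X')=D(X\cap X')$. We will add a relation between $\Theta_\xi$ and $A_\xi$ for each $\xi>0$.

Define $\mathbb P_\alpha$ by recursion. Let $1=(\varnothing,\varnothing)$ and $R_\xi=\{1\}\cup\bigcup_{\eta<\xi^-}\mathbb P_\eta$. A condition in $\mathbb P_\alpha$ is a pair $p=(X^p,e^p)\in\mathcal M_\alpha$ such that $X^p\subseteq A_{<\alpha}$ is small and
$$e^p=\bigcup_{\xi<\alpha}e^p_\xi,\qquad e^p_\xi\subseteq D_\xi(X^p)\times R_\xi,\qquad |e^p_\xi|<\nu_\xi .$$
Inductively, $R_\xi\subseteq V_{\xi^-}$ when $\xi^->0$, and $e^p_\xi\in H_\xi$. Let $p{\restriction}\xi\in\mathbb P_\xi$ be the restriction of both coordinates to levels less than $\xi$. Write $e^p(z)=\{r:(z,r)\in e^p\}$. We view $e^p_\xi$ as a $\mathbb P_\xi$-name, whose value under a filter $F$ is
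$$E^p_\xi[F]=\{z\in D_\xi(X^p):e^p(z)\cap F\ne\varnothing\}.$$
For $z$ of level $\xi$, the statement "$p$ and $q$ agree at $z$" means that the generic filter on $\mathbb P_\xi$ meets $e^p(z)$ if and only if it meets $e^q(z)$. Whether a condition forces this depends only on the order of $\mathbb P_\xi$, and not on the model over which we force.

Define $q\le p$ if $X^q\supseteq X^p$ and, for all $\xi<\alpha$ and $z\in D_\xi(X^p)$, the condition $q{\restriction}\xi$ forces that $p$ and $q$ agree at $z$.

This is a $G_\alpha$-invariant preorder, so it belongs to $\mathcal M_\alpha$. Restrictions preserve the order. For $r\in\mathbb P_\eta\subseteq\mathbb P_\alpha$, we have $q\le r$ if and only if $q{\restriction}\eta\le r$.

For conditions $p$ and $q$, define the condition
$$q\sqcup p=\bigl(X^q\cup X^p,\ e^q\cup\{(z,r)\in e^p:z\notin D(X^q)\}\bigr).$$

**Lemma 4.1.** Suppose that for every $\xi$ and $z\in D_\xi(X^p\cap X^q)$, every common extension of $p{\restriction}\xi$ and $q{\restriction}\xi$ forces that $p$ and $q$ agree at $z$. Then $q\sqcup p\le p,q$. In particular this holds if $X^p\cap X^q=\varnothing$, or if $q\in\mathbb P_\eta$ and $q\le p{\restriction}\eta$.

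*Proof.* Clearly $q\sqcup p\le q$. We show $(q\sqcup p){\restriction}\xi\le p{\restriction}\xi$ by induction on $\xi$. At $z\in D(X^p)\setminus D(X^q)$ the two sets $e(z)$ are equal. At $z\in D(X^p)\cap D(X^q)$ the hypothesis applies. ∎

## 5. A generic filter in the ground model

**Proposition 5.1.** There is a definable assignment $u\mapsto p_u$ of conditions to supports with the following properties.

(a) $X^{p_u}=A(u)$, $u$ supports $p_u$, $p_u{\restriction}\xi=p_{u\restriction\xi}$, and $p_v\le p_u$ whenever $u\subseteq v$.

(b) Suppose $q\le p_u$, and $v\supseteq u$ supports $q$ and satisfies $X^q\subseteq A(v)$. Then there is a move $g$ for $u\subseteq v$, with chain $w$, such that $p_{v\cup w}\le gq$.

*Proof.* The idea is that the labels of $w$ describe each level of $q$ before that level is reached.

**Step 1: tasks.** A *task* consists of the following data:

* supports $u\subseteq v$, with enumerations $b_\eta$ of the nonempty sets $v_\eta\setminus u_\eta$;
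* a condition $q$ supported by $v$, with $X^q\subseteq A(v)$;
* a function $\rho$ witnessing that $L=\operatorname{lev}(v)$ is thin;
* for each infinite $\xi\in L$, a relation $S_\xi\subseteq\xi\times\xi$ isomorphic to membership on the transitive closure of $\{d_\xi\}$.

Here $d_\xi=(v{\restriction}\xi,e^q_\xi)\in H_\xi$, for every ordinal $\xi$. Let $\sigma_\eta$ list the sets
$$S_\xi\cap(\eta\times\eta)\qquad(\xi\in L\setminus\omega,\ \rho(\xi)<\eta)$$
in increasing order of $\xi$, indexed by an ordinal. That ordinal is less than $\nu_\eta$, so
$$\ell_\eta=(d_\eta,d_{\eta+1},\rho{\restriction}\eta,\sigma_\eta)\in H_\eta .$$
These labels determine a chain $w$ over $v$ and a move $g$.

Let $i$ be a column of level $\xi>0$, and put $s=(v\cup w){\restriction}\xi$. The task *claims* the pair $(s,i)$ in two cases:

* (I) $i\in w$;
* (II) $i\in u$ and $\operatorname{lev}(w)$ is cofinal in $\xi$.

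In both cases $\xi\in L$. The *value* of the claim is
$$\{(y,x,r):((y,(i,x)),r)\in e^{gq}\}.$$
This set has size less than $\nu_\xi$. It is also supported by $s$. Indeed, $g$ is $(v\cup w)$-tame, so $v\cup w$ supports $gq$, and each member of $G_\xi(s)$ extends to a permutation acting flatly on $A(v\cup w)$.

**Step 2: two tasks claiming the same pair give it the same value.** Use primes for the second task. In case (I) we have $s(i){\restriction}\xi=s$. In case (II) this fails, since $s(i)\subseteq u$ and $s$ meets $w$. So both claims fall under the same case.

We first show that $d_\xi=d'_\xi$. In case (I), both are recorded in the label of $i$.

In case (II), fix $i'\in w'{\restriction}\xi$. By (2.2), every member of $w{\restriction}\xi$ whose level is at least that of $i'$ is $\succeq i'$. Such a column is not in $v'$, because $v'$ is downward closed. It therefore lies in $w'$. Hence $\ell_\eta=\ell'_\eta$ for a set of $\eta$ cofinal in $\xi$.

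If $\xi=\eta+1$, this gives $d_\xi=d'_\xi$ at once. If $\xi$ is a limit, it first gives $\rho{\restriction}\xi=\rho'{\restriction}\xi$. So for $\eta>\rho(\xi),\rho'(\xi)$, the entry for $\xi$ occupies the same position in $\sigma_\eta$ and in $\sigma'_\eta$. Thus $S_\xi$ and $S'_\xi$ agree on $\eta\times\eta$ for cofinally many $\eta<\xi$. They are equal, and again $d_\xi=d'_\xi$.

It follows that $e^q_\xi=e^{q'}_\xi$, and that $w{\restriction}\xi=s\setminus(v{\restriction}\xi)=w'{\restriction}\xi$. Hence $g{\restriction}\xi=g'{\restriction}\xi$. The maps $g^{-1}$ and $g'^{-1}$ also agree on $\{i\}\times C_\xi$: in case (I) the label of $i$ records $b_\xi$, and in case (II) both act flatly. So the two values are equal.

Let $T(s,i)$ be this common value if $(s,i)$ is claimed by some task, and $\varnothing$ otherwise.

**Step 3: the conditions $p_u$.** For a small set $y$, let $\operatorname{cl}(y)$ be the least support $u$ with $y\subseteq A(u)$. For $\xi>0$, $y\in\Theta_\xi$ and $i\in I_\xi$, put
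$$s(y,i)=\bigl(s(i){\restriction}\xi\bigr)\cup\bigcap_{\eta<\xi}\operatorname{cl}(y\setminus A_{<\eta}).$$
For $z=(y,(i,x))$, define
$$e^\infty(z)=\{r:(y,x,r)\in T(s(y,i),i)\}.$$
Let $X^{p_u}=A(u)$, and let $e^{p_u}(z)=e^\infty(z)$ for $z\in D(A(u))$.

If $z\in D_\xi(A(u))$, then $i\in u_\xi$ and $s(y,i)$ is a downward closed subset of $u{\restriction}\xi$. By (2.1), $|e^{p_u}_\xi|<\nu_\xi$.

Suppose $h$ acts flatly on $A(u)$. For all sufficiently large $\eta<\xi$ it preserves the column of each atom in $y\setminus A_{<\eta}$, so $s(hy,i)=s(y,i)$. It also fixes $T(s(y,i),i)$ and sends $(i,x)$ to $(i,hx)$. Hence $u$ supports $p_u$, and $p_u$ is a condition. The rest of (a) is immediate.

**Step 4: proof of (b).** Complete $u,v,q$ to a task, with chain $w$ and move $g$. Then $gq\le gp_u=p_u$ and $X^{gq}\subseteq A(u\cup w)$.

Let $z=(y,(i,x))\in D_\xi(X^{gq})\setminus D_\xi(A(u))$, and let $s=(v\cup w){\restriction}\xi$. Certainly $s(y,i)\subseteq s$. If $i\in w$, equality holds because $s(i){\restriction}\xi=s$. If $i\in u$, then $y$ meets $A(w)$ on a set of levels cofinal in $\xi$, and equality follows from (2.2). In either case the task claims $(s(y,i),i)$, so $e^\infty(z)=e^{gq}(z)$.

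Now $p_{v\cup w}{\restriction}\xi\le gq{\restriction}\xi$ follows by induction on $\xi$. The pairs outside $D(A(u))$ were just treated. For $z\in D_\xi(A(u))$, the condition $gq{\restriction}\xi$ forces that $gq$ agrees at $z$ with $p_u$, and hence with $p_{v\cup w}$. ∎

Let $\Gamma_\alpha$ be the filter on $\mathbb P_\alpha$ generated by the $p_u$ with $\operatorname{lev}(u)\subseteq\alpha$. Then $\Gamma_\alpha\cap\mathbb P_\eta=\Gamma_\eta$ for $\eta\le\alpha$. For such $u$, and $q\in\mathbb P_\alpha$, part (b) gives:
$$\text{if }q\le p_u,\text{ then }gq\in\Gamma_\alpha\text{ for some }g\in G_\alpha(u).\tag{5.1}$$
It follows that $\Gamma_\alpha$ is generic over $\mathcal M_\alpha$. Given a dense set supported by $u$, choose $q\le p_u$ in it and apply (5.1).

## 6. The intermediate model

Since $A_0$ is countably infinite, we may regard $c$ as a Cohen or random point $(c_a)_{a\in A_0}$ of $(2^\omega)^{A_0}$.

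In the Cohen case, let $\mathbb C$ consist of the finite partial functions from $A_0\times\omega$ to $2$.

In the random case, a condition in $\mathbb C$ is an injective $\omega$-sequence from $A_0$ with small range, together with a Borel subset of $(2^\omega)^\omega$ of positive measure. It represents an event in $(2^\omega)^{A_0}$. Order the conditions by inclusion modulo null sets, and adjoin a pure top element.

In both cases $\mathbb C$ is an invariant member of $\mathcal M_1$. Let $K$ be the filter on $\mathbb C$ given by $c$. For $\alpha\ge1$ put $\mathbb Q_\alpha=\mathbb P_\alpha\times\mathbb C$ and $K_\alpha=\Gamma_\alpha\times K$.

**Lemma 6.1.** $K_\alpha$ is generic over $\mathcal M_\alpha$.

*Proof.* The model $\mathcal M_\alpha[\Gamma_\alpha]$ is coded inside $V$, so the Cohen case follows from the product lemma.

In the random case, let $\mathcal D\subseteq\mathbb Q_\alpha$ be dense and supported by $u$, where $u_0\ne\varnothing$ and $\operatorname{lev}(u)\subseteq\alpha$. Put $\mathcal D'=\{b:\exists q\in\Gamma_\alpha\ (q,b)\in\mathcal D\}$. Let $B$ be any positive event depending only on the coordinates in $A_0(u)$. Choose $(q,b)\in\mathcal D$ below $(p_u,B)$.

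Apply Proposition 5.1(b) repeatedly, with increasing supports $v$ that cover the coordinates of $b$ and include the previous chains. This gives $g_n\in G_\alpha(u)$ with $g_nb\in\mathcal D'$, such that the events $g_nb$ use pairwise disjoint sets of coordinates outside $A_0(u)$.

Given the coordinates in $A_0(u)$, these events are independent and have the same conditional probability. Their union therefore contains almost every point at which that probability is positive. Up to a null set, those points form a positive subevent of $B$ depending only on $A_0(u)$. Since $B$ was arbitrary, countably many members of $\mathcal D'$ cover a set of measure one. So $K$ meets $\mathcal D'$. ∎

Let $N^\alpha$ be the class of pure sets of $\mathcal M_\alpha[K_\alpha]$. These classes form an increasing sequence of transitive ZF models between $V$ and $V[c]$. Define
$$N=\bigcup_{\alpha\ge1}N^\alpha .$$

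**Lemma 6.2.** If $x\in N$ and $x\subseteq N^\eta$, then $x\in N^{\eta+1}$.

*Proof.* Write $x=\tau^{K_\alpha}$ with $\alpha>\eta$. Let $u$ support $\tau$, with $\operatorname{lev}(u)\subseteq\alpha$. Choose a set $S\in\mathcal M_\eta$ of $\mathbb Q_\eta$-names whose values include all members of $x$.

*Claim.* Suppose $\sigma\in S$, $q\le p_u$ and $(q,b)\Vdash\sigma\in\tau$. Then every common extension of $(q{\restriction}(\eta+1),b)$ and $(p_u,1)$ forces $\sigma\in\tau$.

If not, some such extension $(q',b')$ forces $\sigma\notin\tau$. Choose $v\supseteq u$ with $X^q\cup X^{q'}\subseteq A(v)$, and let $g$ be a move for $u\cup(v{\restriction}\eta)\subseteq v$. Then $g\in G_\alpha(u)$ and $g{\restriction}\eta$ is the identity. So $gq\le p_u$ and $(gq,b)\Vdash\sigma\in\tau$. On levels at least $\eta$, the set $X^{gq}\cap X^{q'}$ is contained in $A(u)$.

We check Lemma 4.1 for $gq$ and $q'$. Let $z\in D_\xi(X^{gq}\cap X^{q'})$.

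* If $\xi\le\eta$, then $g$ fixes $z$ and every member of $R_\xi$. So $z\in D_\xi(X^q)$ and $e^{gq}(z)=e^q(z)$. Agreement follows from $q'\le q{\restriction}(\eta+1)$.
* If $\xi>\eta$, then $z\in D_\xi(A(u))$. Agreement follows because both conditions extend $p_u$.

Thus $(gq,b)$ and $(q',b')$ are compatible. This contradiction proves the claim.

Let $\tau'$ consist of all $(\sigma,t)\in S\times\mathbb Q_{\eta+1}$ such that every common extension of $t$ and $(p_u,1)$ forces $\sigma\in\tau$. By (3.2), $\tau'\in\mathcal M_{\eta+1}$. Its value under $K_{\eta+1}$ is contained in $x$ because $p_u\in\Gamma_\alpha$. It contains $x$ by the claim. ∎

By induction on $\gamma$, every member of $N$ of rank less than $\gamma$ lies in $N^{1+\gamma}$. Hence
$$V^N_\gamma=V_\gamma^{N^{1+\gamma}}\in N.\tag{6.1}$$
So $N$ is transitive, almost universal in $V[c]$, and closed under the Gödel operations. It is definable in $V[c]$, since $V$ is definable there by the Laver–Woodin theorem (see [14]). Therefore $N\models\mathrm{ZF}$ [8, Theorem 13.9].

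**Lemma 6.3.** $N^{\xi+1}\ne N^\xi$ for every $\xi\ge1$.

*Proof.* Let $E_\xi=\bigcup_{p\in\Gamma_{\xi+1}}E^p_\xi[\Gamma_\xi]$. For $p\in\Gamma_{\xi+1}$ we have $E_\xi\cap D_\xi(X^p)=E^p_\xi[\Gamma_\xi]$. For $a\in A_\xi$, put $E(a)=\{y:(y,a)\in E_\xi\}$. We claim that these sets are pairwise distinct and that none belongs to $\mathcal M_\xi[K_\xi]$.

Let $a\ne a'$ be in $A_\xi$, let $\tau\in\mathcal M_\xi$ be a $\mathbb Q_\xi$-name, and let $(p,b)\in\mathbb Q_{\xi+1}$. Enlarging $X^p$, we may assume that $a,a'\in X^p\subseteq A(v)$ for a support $v$. Take a chain $w$ over $v$ on a sparse cofinal subset of $\xi$, and put
$$y=\{(i,(0,\varnothing)):i\in w\}.$$
Then $y\in\Theta_\xi$, and neither $(y,a)$ nor $(y,a')$ is in $D(X^p)$.

Choose $(r,b')\le(p{\restriction}\xi,b)$ in $\mathbb Q_\xi$ deciding "$y\in\tau$", with $y\subseteq X^r$. The condition $r\sqcup p$ forces both pairs out of $E_\xi$. Adding $((y,a),1)$ to its second coordinate gives another extension of $r$ and $p$, which forces $(y,a)$ in and $(y,a')$ out. The claim follows by density.

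Define pure codes for atoms recursively. Put $\ulcorner a\urcorner=(0,c_a)$ for $a\in A_0$, and
$$\ulcorner a\urcorner=\bigl(\xi,\{\{\ulcorner a'\urcorner:a'\in y\}:y\in E(a)\}\bigr)\qquad(a\in A_\xi,\ \xi>0).$$
By induction this map is injective, and its restriction to $A_{<\alpha}$ lies in $\mathcal M_\alpha[K_\alpha]$. For $a\in A_\xi$ we thus have $\ulcorner a\urcorner\in N^{\xi+1}$. If it were in $N^\xi$, we could decode $E(a)$ in $\mathcal M_\xi[K_\xi]$. ∎

**Proof of Theorem (1).** Each $x\in N$ lies in some $N^\eta$, and then $V(x)\subseteq N^\eta\ne N$.

Next, there is no $\eta$ such that every set of $N$ is, in $N$, a surjective image of a subset of $N^\eta$. Suppose there were. Given $x\in N$, take $Y\subseteq N^\eta$ and a surjection $f\in N$ from $Y$ onto the transitive closure of $\{x\}$. By Lemma 6.2, both $Y$ and the relation $f(y)\in f(y')$ belong to $N^{\eta+1}$. Well-founded recursion recovers $f$ there. So $x\in N^{\eta+1}$ for every $x\in N$, contradicting Lemma 6.3.

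By Lemma 6.2 and induction, $\mathcal P^\gamma(\mu)^N\subseteq N^{1+\gamma}$ for every $\mu$. So $\mathsf{KWP}$ fails in $N$.

Finally, suppose a condition of some forcing $\mathbb B\in N^\eta$ forced choice over $N$. Using names for enumerations, every set of $N$ would be a surjective image of a subset of some $\mathbb B\times\mu\subseteq N^\eta$. We have just seen that this is impossible. ∎

## 7. Elementary embeddings

Fix $j,\kappa,\alpha$ as in Theorem (2), and put $\beta=j(\alpha)$. Then $\lambda'$ is also a fixed point, and $\kappa$ and $j(\kappa)$ are inaccessible. Up to any level below $\lambda$, the constructions of Sections 2–4 are computed correctly in $V_\lambda$. The same holds for $\lambda'$. Thus $j(G_\alpha)=G_\beta$, $j(\mathbb P_\alpha)=\mathbb P_\beta$, and so on. We will not apply $j$ to $\Gamma_\alpha$.

Let $\mathcal U$ be the set of supports with levels below $\alpha$. Let $Y$ be the set of columns of level at least $\kappa$ in $\bigcup_{u\in\mathcal U}j(u)$, and let $L=\operatorname{lev}(Y)$. For $\xi\in L$, put $\gamma(\xi)=\kappa$ if $\xi<j(\kappa)$, and $\gamma(\xi)=\alpha$ otherwise. In both cases $\xi<j(\gamma(\xi))$.

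**Lemma 7.1.** $L$ is sparse. For $\xi\in L$, we have $\gamma(\xi)<\xi^-$ and $|Y_\xi|<\xi^-$.

*Proof.* If $\xi\ge\kappa$ is a level of $j(u)$, then $\kappa\le\xi^-\in j(\operatorname{lev}(u)^-)$. So $\xi^->\kappa$ by Lemma 2.1(d). If $\xi\ge j(\kappa)$, then $\xi^-\ge j(\kappa)>\alpha$.

Write $\gamma=\gamma(\xi)$. The finite set $j(u)_\xi$ depends only on $u{\restriction}\gamma$. The number $\mu_\gamma$ of supports with levels below $\gamma$ is less than every fixed point above $\gamma$. So $|Y_\xi|\le\mu_\gamma<\xi^-$. Finally, apply Lemma 2.1(b) with $\mu_\kappa$ to $L\cap j(\kappa)$, with $\mu_\alpha$ to $L\setminus j(\kappa)$, and likewise to their images under $\xi\mapsto\xi^-$. ∎

Choose a chain $w$ over $\varnothing$, with set of levels $L$, which is disjoint from $Y$. This is possible because there are at least $|\xi|$ choices of label at level $\xi$. For the same reason, we can also make $w$ disjoint from any one prescribed support. For $h\in G_\beta$, write $h^j=j(h{\restriction}\alpha)\in G_\beta$.

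The next lemma corrects $j$ by automorphisms so that the result is supported by $w$.

**Lemma 7.2.** There are $\pi_u\in G_\beta$, for $u\in\mathcal U$, such that:

(i) $\pi_u{\restriction}\kappa$ is the identity, and $\pi_u$ maps $A_\xi(j(u))$ into $A_\xi(w)$ for $\xi\ge\kappa$;

(ii) if $u\subseteq v$, then $\pi_u^{-1}\pi_v\in G_\beta(j(u))$;

(iii) if $h\in G_\beta(w)$ and $h{\restriction}\alpha$ is $u$-tame, then $\pi_u^{-1}h^{-1}\pi_uh^j\in G_\beta(j(u))$.

*Proof.* We define the twists of all the $\pi_u$ by recursion on $\xi<\beta$, making $\pi_u$ tame for $u\cup j(u)\cup w$. Statements (ii) and (iii) say that certain permutations act flatly on each $A_\xi(j(u))$, so they can be checked level by level.

For $\xi\notin L$, use trivial twists. If $\xi<\kappa$, the requirements hold because $h^j$ and $h$ agree below $\kappa$. If $\xi\ge\kappa$, they hold because $A_\xi(j(u))$ is empty.

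Now let $\xi\in L$, and assume (ii) and (iii) below $\xi$. Put $\gamma=\gamma(\xi)$ and $Z=A_\xi(Y)$. All flat actions in the rest of the proof are at level $\xi$. In particular $\pi_u^\flat$ is already defined.

*An action on $Z$.* For $h\in G_\beta(w)$, choose $u$ such that $h{\restriction}\alpha$ is $u$-tame, and put
$$m_h=\pi_u^\flat\,k_\xi(h^j)\,(\pi_u^\flat)^{-1}.$$
Since $h^j$ is $j(u)$-tame, its twist commutes with the flat action of $G_\xi(j(u))$. By (ii) below $\xi$, it follows that $m_h$ does not depend on $u$. Also, $m_h$ is the identity outside $Z$.

Given $h$ and $h'$, choose one $u$ that works for both. By (iii) below $\xi$, we have $\pi_u^\flat(h^j)^\flat=h^\flat\pi_u^\flat b^\flat$ for some $b\in G_\xi(j(u))$, and $b^\flat$ commutes with $k_\xi(h'^j)$. So (3.1) gives
$$m_{hh'}=m_h\,h^\flat m_{h'}(h^\flat)^{-1}.$$
Hence $h*z=m_hh^\flat z$ defines an action of $G_\beta(w)$ on $Z$.

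For any $u\in\mathcal U$, if $h{\restriction}\gamma\in G_\gamma(u)$ then $h^j{\restriction}j(\gamma)\in G_{j(\gamma)}(j(u))$. As $\xi<j(\gamma)$, both $k_\xi(h^j)$ and $m_h$ are then the identity on $A_\xi(j(u))$. Thus
$$h{\restriction}\gamma\in G_\gamma(u),\ z\in A_\xi(j(u))\ \Longrightarrow\ h*z=h^\flat z.\tag{7.1}$$
We have $\gamma<\xi^-$ and $|Z|\le\xi^-$, and each coset occurring in $C_\xi$ has an open stabilizer in some $G_\eta$ with $\eta<\xi^-$. So (7.1) shows that Lemma 3.2 applies. It gives an injection $f:Z\to A_\xi(w)$ such that
$$f(h*z)=h^\flat f(z)=hf(z)\qquad(h\in G_\beta(w)).\tag{7.2}$$

*The twists.* Let $k_\xi(\pi_u)$ interchange $z$ and $f(z)$ for $z\in A_\xi(j(u))$, and fix all other atoms. This makes sense because $w\cap Y=\varnothing$. By (7.1), (7.2) and Lemma 3.1, it commutes with the flat action of $G_\xi(u\cup w)$. So it is an admissible twist.

On $A_\xi(j(u))$ we now have $\pi_u=f\circ\pi_u^\flat$. This gives (i) and (ii) at level $\xi$. For (iii), let $z\in A_\xi(j(u))$. By (7.2),
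$$h^{-1}\pi_uh^jz=h^{-1}f\bigl(m_h\pi_u^\flat(h^j)^\flat z\bigr)=f\bigl((h^{-1}\pi_uh^j)^\flat z\bigr).$$
Applying $\pi_u^{-1}$ gives $(\pi_u^{-1}h^{-1}\pi_uh^j)^\flat z$, as required. ∎

Let $M$ be the set of elements of $\mathcal M_\alpha$ of rank less than $\lambda$, and let $M'$ be the set of elements of $\mathcal M_\beta$ of rank less than $\lambda'$. These are exactly the elements coded in $V_\lambda$ and $V_{\lambda'}$, respectively. So $j$ restricts to an elementary embedding $M\to M'$. Define
$$J(x)=\pi_u(j(x)),\qquad\text{where }u\in\mathcal U\text{ supports }x\in M.$$
Since $j(u)$ supports $j(x)$, part (ii) shows that $J(x)$ does not depend on $u$. On any finite set, $J$ agrees with $j$ followed by an automorphism of $M'$. So $J:M\to M'$ is elementary.

Let $h\in G_\beta(w)$ and $x\in M$. Choose $u$ supporting $x$ and $hx$ such that $h{\restriction}\alpha$ is $u$-tame. By (iii),
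$$J(hx)=\pi_uh^jj(x)=h\pi_uj(x)=hJ(x).$$
Thus $w$ supports $J$, and $J\in\mathcal M_\beta$. Moreover, $J$ agrees with $j$ on pure sets, fixes $\mathbb C$ pointwise, and sends the preorder $\mathbb Q_\alpha$ to $\mathbb Q_\beta$.

**Lemma 7.3.** There is $q^*\in\mathbb P_\beta$ with $X^{q^*}=A(w)$ such that, for all $p\in\mathbb P_\alpha$, every common extension of $q^*$ and $p$ extends $J(p)$.

*Proof.* For $p\in\mathbb P_\alpha$, part (i) shows that $J(p){\restriction}\kappa=p{\restriction}\kappa$, and that the atoms of $X^{J(p)}$ of level at least $\kappa$ lie in $A(w)$. For $\xi\in L$ we have $\xi>\kappa$, so $D_\xi(X^{J(p)})\subseteq D_\xi(A(w))$. Also $J(p){\restriction}(\xi+1)=J(p{\restriction}\gamma(\xi)){\restriction}(\xi+1)$.

Put $X^{q^*}=A(w)$. For $\xi\in L$, let $e^{q^*}_\xi$ consist of the pairs $(z,r)$ with $r\in R_\xi$ such that
$$\exists p\in\mathbb P_{\gamma(\xi)}\ \exists r'\ \bigl[(z,r')\in e^{J(p)}_\xi\text{ and }r\le p,r'\bigr].$$
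This set has size at most $|\xi|$. Since $w$ supports $J$, it supports $q^*$. So $q^*$ is a condition.

Let $F\subseteq\mathbb P_\xi$ be a filter. Any two members of $F\cap R_\xi$ have a common extension in $F\cap R_\xi$, and $\mathbb P_{\gamma(\xi)}\subseteq R_\xi$. Hence
$$E^{q^*}_\xi[F]=\bigcup\{E^{J(p)}_\xi[F]:p\in F\cap\mathbb P_{\gamma(\xi)}\}.\tag{7.3}$$

We prove by induction on $\xi\le\beta$ that, for all $p\in\mathbb P_\alpha$, every $t\in\mathbb P_\xi$ extending $q^*{\restriction}\xi$ and $p{\restriction}\xi$ extends $J(p){\restriction}\xi$. Limit steps and steps across levels outside $L$ are immediate.

Let $\xi\in L$ and $\gamma=\gamma(\xi)$. Suppose $t\in\mathbb P_{\xi+1}$ extends the restrictions of $q^*$ and $p$. Let $F\subseteq\mathbb P_\xi$ be generic with $t{\restriction}\xi\in F$. By induction, $J(p'){\restriction}\xi\in F$ for every $p'\in F\cap\mathbb P_\gamma$.

If $p''\le p'$ both lie in $F\cap\mathbb P_\gamma$, then $J(p'')\le J(p')$. Therefore
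$$E_\xi^{J(p'')}[F]\cap D_\xi(X^{J(p')})=E_\xi^{J(p')}[F].$$
The set $F\cap\mathbb P_\gamma$ is directed and contains $p{\restriction}\gamma$. So (7.3) gives
$$E^{q^*}_\xi[F]\cap D_\xi(X^{J(p)})=E^{J(p)}_\xi[F].$$
Since $t\le q^*{\restriction}(\xi+1)$, the same equation holds with $t$ in place of $q^*$. Thus $t\le J(p){\restriction}(\xi+1)$. ∎

**Proof of Theorem (2).** Call a pair $(J',q)$ *good* if:

* $J'\in\mathcal M_\beta$ is an elementary embedding $M\to M'$ which agrees with $j$ on pure sets, fixes $\mathbb C$ pointwise, and sends $\mathbb Q_\alpha$ to $\mathbb Q_\beta$;
* $q\in\mathbb P_\beta$, and for all $p\in\mathbb P_\alpha$, every common extension of $q$ and $p$ extends $J'(p)$.

We have shown that $(J,q^*)$ is good. If $(J',q)$ is good and $g\in G_\beta$, then $(gJ'g^{-1},gq)$ is good. By (5.1) with $u=\varnothing$, there is therefore a good pair $(J',q)$ with $q\in\Gamma_\beta$. For any such pair, $J'[K_\alpha]\subseteq K_\beta$.

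In the permutation models, define $\mathrm{Nm}_0(\mathbb Q)=\varnothing$ and $\mathrm{Nm}_{\eta+1}(\mathbb Q)=\mathcal P(\mathrm{Nm}_\eta(\mathbb Q)\times\mathbb Q)$, taking unions at limits. The values of the names in $\mathrm{Nm}_\eta(\mathbb Q)$ are exactly the pure sets of rank less than $\eta$ in the extension. By (6.1), the values of $\mathrm{Nm}_\alpha(\mathbb Q_\alpha)$ form $V^N_\alpha$, and those of $\mathrm{Nm}_\beta(\mathbb Q_\beta)$ form $V^N_\beta$.

The first set of names belongs to $M$, and $J'$ sends it to the second. The forcing relations with quantifiers restricted to these sets are computed correctly in $M$ and $M'$. By the forcing theorem,
$$\hat J(\tau^{K_\alpha})=J'(\tau)^{K_\beta}\qquad(\tau\in\mathrm{Nm}_\alpha(\mathbb Q_\alpha))$$
is a well-defined elementary embedding $V^N_\alpha\to V^N_\beta$. It is a pure set of $\mathcal M_\beta[K_\beta]$, so it belongs to $N$. Applying it to check names shows that it extends $j{\restriction}V_\alpha$. ∎

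## 8. Preservation of large cardinals

We now prove Theorem (3).

**Extendible cardinals.** Let $\delta$ be extendible in $V$, and let $\eta>\delta$. Choose a fixed point $\lambda>\eta$ and an elementary $j:V_\lambda\to V_{\lambda'}$ with critical point $\delta$ and $j(\delta)>\lambda$. Apply part (2) with $\alpha=\eta+1$. Together with part (1), this also proves the Corollary.

**Supercompact cardinals.** Let $\delta$ be supercompact in $V$, let $\beta>\delta$, and let $x\in V_\beta^N$. Write $x=\tau^{K_\beta}$ with $\tau\in\mathrm{Nm}_\beta(\mathbb Q_\beta)$. Let $u$ support $\tau$, with $\operatorname{lev}(u)\subseteq\beta$.

Take a fixed point $\lambda'>\beta$. There are $\lambda<\delta$ and an elementary $j:V_\lambda\to V_{\lambda'}$ with $j(\operatorname{crit}j)=\delta$ and
$$j(\alpha,\bar\tau,\bar u,\bar p)=(\beta,\tau,u,p_u)$$
for some $\alpha,\bar\tau,\bar u,\bar p$. By elementarity, $\lambda$ is a fixed point.

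Carry out Section 7 with $w$ disjoint from $\bar u$. Since $X^{\bar p}=A(\bar u)$, Lemma 4.1 gives a condition $t\le q^*,\bar p$. Then $(J,t)$ is good, and $t\le J(\bar p)=\pi_{\bar u}p_u$. By (5.1), choose $g\in G_\beta(u)$ with $g\pi_{\bar u}^{-1}t\in\Gamma_\beta$.

Conjugating $(J,t)$ by $g\pi_{\bar u}^{-1}$ gives a good pair whose condition lies in $\Gamma_\beta$. The range of its embedding contains $g\pi_{\bar u}^{-1}J(\bar\tau)=g\tau=\tau$. So the resulting embedding $\hat J:V^N_\alpha\to V^N_\beta$ has $x$ in its range, and it sends its critical point to $\delta$.

**Vopěnka's Principle.** Assume it holds in $V$. Let $\mathcal K$ be a proper class of structures, definable in $N$, whose language lies in $V^N_\zeta$. By reflection in $V[c]$, there is a club class $C$ of fixed points above $\zeta$ such that, for each $\alpha\in C$:

* $V_\alpha^N$ computes $\mathcal K$ correctly;
* the ranks of members of $\mathcal K$ are unbounded in $\alpha$.

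We take $\zeta$ large enough that $V^N_\zeta$ also contains the parameters defining $\mathcal K$. Since $V[c]$ is a set-generic extension, we may shrink $C$ so that it is definable in $V$.

For each limit point $\mu$ of $C$, let $\lambda$ be the second member of $C$ above $\mu$, and consider the structure
$$(V_\lambda,\in,C\cap\lambda,\mu,(\eta)_{\eta\le\zeta}).$$
Vopěnka's Principle gives an elementary embedding $j$ between two distinct such structures. Its critical point $\kappa$ satisfies $\zeta<\kappa\le\mu$.

The ordinal $\kappa$ is a limit point of $C$. Otherwise $\theta=\min(C\setminus\kappa)$ would be definable from an ordinal below $\kappa$. Then $j$ would restrict to a nontrivial elementary embedding of $V_{\theta+2}$ into itself, contrary to Kunen's theorem.

Consequently $j(\kappa)$ is a limit point of $C$. So $\alpha=\min(C\setminus(\kappa+1))$ satisfies $\alpha<\min(\lambda,j(\kappa))$, and $j(\alpha)\in C$. Part (2) gives an embedding $\hat J:V^N_\alpha\to V^N_{j(\alpha)}$ in $N$. Its critical point is $\kappa$, so it fixes $V_\kappa^N$ pointwise.

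Take $\mathfrak A\in\mathcal K$ with rank in $[\kappa,\alpha)$. Then $\hat J(\mathfrak A)\in\mathcal K$ has rank at least $j(\kappa)>\alpha$, so it differs from $\mathfrak A$. The restriction of $\hat J$ is an elementary embedding of $\mathfrak A$ into $\hat J(\mathfrak A)$, and it lies in $N$. ∎
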